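\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RE}{\mathbb R}
\newcommand{\CO}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\ome}{\omega}
\newcommand{\bg}{\mathbf g}
\newcommand{\bn}{\mathbf n}
\newcommand{\bG}{\mathbf G}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Kinetic limit for concentrated nonlinearities]{The kinetic limit for a NLS equation with nonlinearities concentrated at random points in dimension three}
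\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equation in $\RE^3$ with defocusing nonlinear point interactions at the points of a Poisson process of density $\ve$. The initial datum is a Gaussian wave with an arbitrary integrable phase space density. Its amplitude and the coupling constants are of order one. We prove that, on space and time scales $\ve^{-1}$ and for all macroscopic times, the solution is locally Gaussian in the limit $\ve\to0$ and its phase space density solves a nonlinear, spatially inhomogeneous Boltzmann equation. The collision operator is inelastic and is given by the exact response of one nonlinear centre to a stationary Gaussian wave. The limit equation is globally well posed and conserves mass and energy. The proof uses no perturbation series.
\end{abstract}

\maketitle

\section{Introduction}

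The purpose of this paper is to derive a nonlinear Boltzmann equation from the three dimensional Schr\"odinger equation with many concentrated nonlinearities. The only small parameter is the density of the points that carry them.

Given distinct centres $y_1,\dots,y_N\in\RE^3$, the equation reads
\begin{equation}\label{model}
\begin{gathered}
i\partial_t\psi=-\Delta\psi-\sum_j q_j(t)\,\delta_{y_j},\\
\psi(t,x)=\frac{q_j(t)}{4\pi|x-y_j|}+F(q_j(t))+o(1)\quad\text{as }x\to y_j .
\end{gathered}
\end{equation}
The unknowns $q_j$ are called charges, and
\[
F(q)=\alpha q+\gamma|q|^{2\mu}q .
\]
For $\gamma=0$ these are the point interactions of \cite{AGHH}. The Cauchy problem for power nonlinearities was solved in \cite{ADFT}. Cacciapuoti, Finco, Noja and Teta \cite{CFNT} obtained the model with one centre as the point-like limit of a regular nonlinear dynamics. We refer to \cite{Ten} for a survey. As in these works, we use the integral form of \eqref{model}. If $U(t)=e^{it\Delta}$ has kernel $U(t,x)$, this is
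\begin{gather}
\psi(t)=U(t)\psi_0+\psi[q](t),\qquad \psi[q](t)=i\sum_j\int_0^tU(t-s,\cdot-y_j)\,q_j(s)\,ds,\label{field}\\
F(q_j)+\Lambda q_j=(U(t)\psi_0)(y_j)+i\sum_{l\neq j}\int_0^tU(t-s,y_j-y_l)\,q_l(s)\,ds,\label{charge}
\end{gather}
where
\[
\Lambda q(t)=\frac1{4\pi\sqrt{\pi i}}\,\frac d{dt}\int_0^t\frac{q(s)}{\sqrt{t-s}}\,ds .
\]
On the mode $e^{-i\ome t}$ the symbol of $\Lambda$ is $-i\sqrt\ome/4\pi$ for $\ome>0$ and $\sqrt{|\ome|}/4\pi$ for $\ome<0$.

A concentrated nonlinearity is a model of one nonlinear impurity, and \cite{CFNT} explains how it arises from a smaller scale. We address the next question: which macroscopic law governs a medium made of such impurities? Two answers are known in homogenization regimes, where each centre becomes weak. Linear point interactions produce an effective potential \cite{FHT,CCF}. In dimension one, nonlinearities placed on a Poisson process \cite{HKV} produce the usual cubic NLS \cite{HN}. Here the centres keep their strength and become rare, as in the Lorentz gas, and one expects a kinetic equation.

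For linear Schr\"odinger equations with regular random potentials, the Boltzmann equation was derived at weak coupling in \cite{Sp,EY} and at low density in \cite{EE,Mi}. For nonlinear equations, the known derivations belong to wave turbulence and assume a weak nonlinearity. The homogeneous wave kinetic equation was derived by Deng and Hani \cite{DH1,DH2}; see \cite{LS} for equilibrium correlations and \cite{ACG,HSZ} for inhomogeneous problems. Dilute clouds of strongly nonlinear point scatterers have been studied in physics by summing selected diagrams, for monochromatic classical waves in \cite{WG} and with inelastic scattering, for cold atoms, in \cite{BSBW}. The picture behind our collision operator, a single scatterer driven by a random wave, is already present there. We know of no rigorous derivation of a kinetic equation in this regime.

We now describe the setting. Let $n\geq0$ be a bounded function on $\RE^3$ with compact support. The centres are the points of a Poisson process $\Pi$ of intensity
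\[
\lambda(dy)=\ve\,n(\ve y)\,dy .
\]
Thus there are about $\ve^{-2}$ centres, and both the size of the cloud and the mean free path are of order $\ve^{-1}$. Let $0\leq f_0\in L^1(\RE^6)$, let $W_0$ be a complex white noise on $\RE^3$ independent of $\Pi$, and set
\begin{equation}\label{datum}
\psi_0^\ve(x)=\int_{\RE^3}\sqrt{f_0(\ve x,k)}\;e^{ik\cdot x}\,W_0(dk).
\end{equation}
Equations \eqref{field} - \eqref{datum} form the \emph{scaled problem}. It has almost surely a unique global solution $\psi^\ve$ (Theorem \ref{t:scaled}).

To define the limit problem, take $0\leq g\in L^1(\RE^3)$ and drive a single centre with the stationary Gaussian wave $h(t)=\int\sqrt{g(k)}\,e^{-i|k|^2t}\,W_0(dk)$. The equation
\[
F(q)+\Lambda q=h,\qquad t\in\RE,
\]
has a unique stationary solution (Proposition \ref{p:response}). Define its power spectrum $S_g$ and its susceptibility $\chi_g$ by
\[
\EE\,q(t)\overline{q(0)}=\int_\RE e^{-i\ome t}S_g(\ome)\,d\ome,\qquad
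\EE\,q(t)\overline{h(0)}=\int_{\RE^3}e^{-i|k|^2t}\chi_g(|k|^2)\,g(k)\,dk,
\]
and put
\begin{equation}\label{collision}
\CC[g](k)=\frac{S_g(|k|^2)}{4\pi^2}-2\Im\chi_g(|k|^2)\,g(k).
\end{equation}
The \emph{limit problem}, in the variables $T=\ve t$, $X=\ve x$, is
\begin{equation}\label{kinetic}
\partial_Tf+2k\cdot\nabla_Xf=n(X)\,\CC[f(T,X,\cdot)](k),\qquad f(0)=f_0 .
\end{equation}
It has a unique global nonnegative solution (Theorem \ref{t:limit}). Our main result is the following.

\begin{theorem}\label{t:main}
Let $\alpha>0$, $\gamma>0$, $\mu>1/5$ and $0\leq f_0\in L^1(\RE^6)$. Let $\psi^\ve$ solve the scaled problem and let $f$ solve \eqref{kinetic}. For every $T\geq0$, with $t=T/\ve$, the following limits hold in probability as $\ve\to0$.
\begin{enumerate}[i)]
\item For every symbol $a\in\mathcal S(\RE^6)$,
\[
\ve^3\big(\psi^\ve(t),\,a(\ve x,-i\nabla)\,\psi^\ve(t)\big)_{L^2}\longrightarrow\int_{\RE^6}a(X,k)f(T,X,k)\,dX\,dk .
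\]
\item For every $a\in C_c(\RE^3)$, all $x_1,\dots,x_m\in\RE^3$ and every bounded Lipschitz function $\Phi$ on $\CO^m$,
\[
\int a(X)\,\Phi\Big(\big(\psi^\ve(t,X/\ve+x_i)\big)_{i\leq m}\Big)dX\longrightarrow\int a(X)\,\EE\,\Phi\Big(\big(u_{X}(x_i)\big)_{i\leq m}\Big)dX,
\]
where $u_X(x)=\int\sqrt{f(T,X,k)}\,e^{ik\cdot x}\,W_0(dk)$.
\end{enumerate}
\end{theorem}

There is no smallness condition on $T$, $n$, $\gamma$ or $f_0$, and $f_0$ need not be regular. The cubic case and all higher powers are included. For $\gamma=0$, formula \eqref{collision} gives the elastic linear Boltzmann operator of a point interaction. For $\gamma>0$ it mixes frequencies. In the cubic case four-wave mixing is the lowest order of this effect (Remark \ref{r:four}), and \eqref{collision} contains all orders.

We now describe the proof. Since the nonlinearity is not small, and in general not analytic, the solution cannot be expanded in a Duhamel series. We prove instead a stability estimate and a consistency estimate.

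\emph{Stability.} After multiplication by a suitable constant phase, $F+\Lambda$ is a strongly monotone operator. The coupling between the centres is given, at complex frequency $z$, by the random matrix
\[
\frac{e^{i\sqrt z|y_j-y_l|}}{4\pi|y_j-y_l|},\qquad j\neq l .
\]
At positive frequencies the moduli in a row add up to about $\ve^{-1}$. We show that on the line $\Im z=K\ve$, once close pairs are removed, the norm of this matrix is at most $CK^{-1/2}(1+|z|)^{1/2}$. Hence, for large $K$, the whole nonlinear system is stable in mean square with growth factor $e^{K\ve t}$. A logarithmic loss in the matrix bound would prevent us from reaching the kinetic time.

\emph{Consistency.} By stability it suffices to solve \eqref{charge} up to an error that is small, with no rate, in mean square. We lift \eqref{kinetic} to an equation for amplitudes indexed by trees of scattering events, and approximate its solution by amplitudes that involve finitely many shapes of trees. These define approximate charges. Only finitely many oscillatory integrals occur, and the Riemann--Lebesgue lemma is enough to treat them.

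Some of the tools have known antecedents. The rotated monotonicity of power nonlinearities is standard for Ginzburg--Landau equations \cite{OY}. Lemma \ref{l:cov} is a continuous time variant of the barrier method of \cite{BSS,SV}. The counting in Lemma \ref{l:gauss} is the double tree argument familiar from Wigner matrices and from message passing algorithms \cite{BLM}.

Several problems remain open. We obtain no rate of convergence. The conditions $\alpha,\gamma>0$ give strong monotonicity, so neither the focusing case nor the pure power $\alpha=0$ of \cite{CFNT} is covered. The condition $\mu>1/5$ is used only to control the closest pairs of centres (Lemma \ref{l:pairs}).

The paper is organized as follows.

\noindent Section \ref{s:2} fixes the notation and contains three technical lemmata.

\noindent Section \ref{s:3} constructs the collision operator and solves the limit problem.

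\noindent Section \ref{s:4} treats well-posedness and stability of the scaled problem.

\noindent Section \ref{s:5} constructs the approximate charges and computes their field.

\noindent Section \ref{s:6} concludes the proof of Theorem \ref{t:main}.

\section{Notation and preliminaries}\label{s:2}

We set $p=2\mu+2$, $p'=p/(p-1)$, $\langle z\rangle=1+|z|$ and
\[
r=\ve^{-1/10}.
\]
Capital letters denote macroscopic variables: $T=\ve t$, $X=\ve x$, $Y=\ve y$. Constants $c,C$ never depend on $\ve$.

\subsection{Fourier--Laplace transform}
For $u$ vanishing on $t<0$ we write $\hat u(z)=\int e^{izt}u(t)\,dt$, with $z=\ome+i\eta$ and $\eta\geq0$. Then $\int e^{-2\eta t}|u|^2dt=(2\pi)^{-1}\int|\hat u(z)|^2d\ome$. We take $\sqrt z$ in the closed first quadrant. The operator $\Lambda$ and the convolution with $iU(\cdot,x)$ are causal, and we define them through their symbols
\[
\Lambda(z)=-\frac{i\sqrt z}{4\pi},\qquad G_z(x)=\frac{e^{i\sqrt z|x|}}{4\pi|x|}.
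\]
The resolvent identity gives
\begin{equation}\label{resolvent}
\int\overline{G_z(x-y)}\,G_z(x-y')\,dx=\frac{\Im G_z(y-y')}{\eta},\qquad \Im G_z(0):=\frac{\Re\sqrt z}{4\pi}.
\end{equation}
For a single centre, Plancherel's theorem in $x$ gives
\begin{equation}\label{onecentre}
\|\psi[q](t)\|_{L^2}^2=\frac1{4\pi^2}\int_0^\infty\sqrt\ome\,\Big|\int_0^te^{i\ome s}q(s)\,ds\Big|^2d\ome .
\end{equation}

\subsection{Multiple stochastic integrals}\label{s:stoch}
A complex white noise $W$ on a measure space is a centred Gaussian linear map with $\EE\,W(A)\overline{W(B)}=\int A\overline B$ and $\EE\,W(A)W(B)=0$. We write $W^+=W$ and $W^-=\overline W$ for the associated random measures. Let
\[
\mathcal N(dY)=\ve\Big(\sum_j\delta_{\ve y_j}(dY)-\ve^{-2}n(Y)\,dY\Big),
\]
and let $M(h)=\int h\prod_v\mathcal N(dY_v)\prod_\ell W_0^{s_\ell}(dk_\ell)$ be a multiple Wiener--It\^o integral, so that diagonals are excluded. We use the following standard facts \cite{Ja,LP,PT}.
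\begin{enumerate}[(a)]
\item (Mecke formula) $\EE\sum_jH(y_j,\Pi\setminus\{y_j\})=\int\EE H(y,\Pi)\,\lambda(dy)$ for $H\geq0$.
\item $\EE|M(h)|^2\leq C\int|h|^2\prod n(Y_v)\,dY_v\prod dk_\ell$, where $C$ depends only on the number of variables.
\item (Diagram formula) For bounded kernels with bounded support, $\EE\prod_iM(h_i)$ is a sum over partitions of all the variables. Each block contains at most one variable of each factor. It consists either of $m\geq2$ Poisson variables, or of two Gaussian variables with opposite signs. In $\prod_ih_i$ one identifies the variables of each block and integrates them against $\ve^{m-2}n(Y)\,dY$ or $dk$, respectively.
\item Adding a point $y$ to $\Pi$ adds $\ve\sum_vM(h|_{Y_v=\ve y})$ to $M(h)$. If $h$ has one more Poisson variable $Y$, and is integrable and square integrable, then
\begin{equation}\label{split}
\sum_jM\big(h(\ve y_j,\cdot)\big)\Big|_{\Pi\setminus\{y_j\}}=\ve^{-1}M(h)+\ve^{-2}M\Big(\int h(Y,\cdot)\,n(Y)\,dY\Big).
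\end{equation}
\end{enumerate}
Both statements in (d) follow by expanding the product of the measures $\mathcal N$ over distinct points.

\subsection{Technical lemmata}
Solutions will be constructed by the Browder--Minty theorem \cite[Th. 26.A]{Ze}: a continuous, strictly monotone and coercive map from a separable reflexive real Banach space to its dual is bijective. The monotonicity comes from the first lemma.

\begin{lemma}\label{l:mono}
There are $\beta\in(0,\pi/2)$ and $c>0$, depending only on $\alpha$ and $\mu$, such that for $a,b\in\CO$ and $\Im z\geq0$
\begin{gather*}
\Re\big[e^{i\beta}(F(a)-F(b))\overline{(a-b)}\big]\geq c\big(|a-b|^2+\gamma|a-b|^p\big),\\
\Re\big[e^{i\beta}\Lambda(z)\big]\geq c|z|^{1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
The derivative of $|q|^{2\mu}q$ in the direction $v$ is $(1+\mu)|q|^{2\mu}v+\mu|q|^{2\mu-2}q^2\bar v$. After multiplication by $e^{i\beta}\bar v$ its real part is at least $((1+\mu)\cos\beta-\mu)|q|^{2\mu}|v|^2$. Choose $\beta>0$ so that the coefficient is positive, integrate along the segment from $b$ to $a$, and use $\int_0^1|b+sv|^{2\mu}ds\geq c|v|^{2\mu}$. The second bound holds because $\arg\Lambda(z)\in[-\pi/2,0]$.
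\end{proof}

\begin{lemma}\label{l:osc}
Let $X_i$ be finitely many distinct points of $\RE^3$, and consider on $\RE^{3m}$ the real function
\[
\phi(Y_1,\dots,Y_m)=\sum_{a<b}c_{ab}|Y_a-Y_b|+\sum_{a,i}c'_{ai}|Y_a-X_i|+\sum_a\kappa_a\cdot Y_a .
\]
If some coefficient is not zero, then $\int Ae^{i\phi/\ve}\to0$ for every $A\in L^1(\RE^{3m})$.
\end{lemma}
\begin{proof}
Each distance is the only non-smooth term at a generic point of its zero set. Hence $\phi$ is not constant. It is real analytic on a connected open set of full measure, so $\nabla\phi\neq0$ almost everywhere. The image of $A\,dY$ under $\phi$ is therefore absolutely continuous, and the Riemann--Lebesgue lemma applies.
\end{proof}

The third lemma bounds a sum of random rank one operators without the logarithm that the matrix Bernstein inequality would give.

\begin{lemma}\label{l:cov}
There are absolute constants $C_*$ and $\ve_0$ such that the following holds for $\ve<\ve_0$. Let $\Pi'$ be a Poisson process with intensity $\lambda'\leq\ve^{9/10}dy$ on a ball $E\subset\RE^3$ of radius at most $\ve^{-5}$. Let $y\mapsto\xi_y$ be a map from $E$ to a Hilbert space, with Lipschitz constant at most $\ve^{-20}$. Assume that
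\begin{gather*}
\|\xi_y\|\leq1,\qquad\int|(\xi_y,v)|^2\lambda'(dy)\leq\|v\|^2\quad\text{for all }v,\\
|(\xi_y,\xi_{y'})|\leq\ve^{1/20}\quad\text{if }|y-y'|\geq r .
\end{gather*}
Then $\PP\big(\|\sum_{y\in\Pi'}\xi_y\xi_y^*\|>C_*\big)\leq\ve^{30}$.
\end{lemma}
\begin{proof}
\emph{Step 1: reductions.} Let $\|v\|=1$ and $\delta=\ve^{1/40}$. Suppose that $|(\xi_y,v)|>2\delta$ at $L$ points with mutual distances at least $r$. Adding these vectors with suitable phases, we get $2\delta L\leq(L+L^2\delta^2)^{1/2}$, so $L\leq\delta^{-2}$. The set where $|(\xi_y,v)|>2\delta$ is thus covered by at most $\delta^{-2}$ balls of radius $r$, and
\[
\int|(\xi_y,v)|^4\lambda'(dy)\leq4\delta^2+C\ve^{9/10}r^3\delta^{-2}\leq5\ve^{1/20}.
\]
Replace $\xi_y$ by its value at the nearest point of an $\ve^{40}$-net of $E$. Outside an event of exponentially small probability $\#\Pi'\leq\ve^{-16}$, and then $\|\sum\xi_y\xi_y^*\|^{1/2}$ changes by at most $\ve^{12}$. Dividing also by $2$, we may assume the following, with $N=\ve^{-140}$ and $a=1/2800$. The map $\xi$ takes at most $N$ values, the space has dimension at most $N$, $\|\xi_y\|\leq1$, and
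\begin{equation}\label{24}
\int|(\xi_y,v)|^2\lambda'(dy)\leq\|v\|^2,\qquad\int|(\xi_y,v)|^4\lambda'(dy)\leq N^{-a}\|v\|^4 .
\end{equation}

\emph{Step 2: the barrier.} Put $m=16/a$, $\theta=a/32$ and $u=2^{m+1}\geq2/\theta$. Give the points independent uniform arrival times in $[0,1]$. Let $A_s$ be the sum of $\xi_y\xi_y^*$ over the points that have arrived by time $s$, and let
\[
R_s=\big(u(1+s)-A_s\big)^{-1},\qquad s_1=\inf\{s:\ \max_y(\xi_y,R_s\xi_y)>\theta\}.
\]
Between arrivals $\dot R=-uR^2$. An arrival at $y$, at a time $s\leq s_1$, replaces $R$ by
\[
R'=R+c_y\,R\xi_y\xi_y^*R,\qquad c_y=\big(1-(\xi_y,R\xi_y)\big)^{-1}\in[1,2].
\]
In particular $R_s$ is well defined and positive for $s\leq s_1\wedge1$. If $s_1>1$, then $\|A_1\|\leq2u$. It is therefore enough to prove $\PP(s_1\leq1)\leq C/N$.

\emph{Step 3: a rough bound on $R_s$.} Write $R'=R^{1/2}(1+c_yvv^*)R^{1/2}$ with $v=R^{1/2}\xi_y$, so that $c_y\|v\|^2\leq1$. The Lieb--Thirring inequality $\tr(R^{1/2}BR^{1/2})^m\leq\tr R^mB^m$ for positive matrices \cite{LT} gives
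\[
\tr R'^m\leq\tr R^m+2^{m+1}(\xi_y,R^{m+1}\xi_y).
\]
By \eqref{24}, the jumps contribute at most $2^{m+1}\tr R^{m+1}$ to the drift of $\tr R^m$. The continuous motion contributes $-mu\tr R^{m+1}$. Hence $\tr R^m_{s\wedge s_1}$ is a nonnegative supermartingale that starts below $N$. Since $ma/8=2$, the maximal inequality gives
\begin{equation}\label{rough}
\PP\Big(\sup_{s\leq s_1\wedge1}\|R_s\|>N^{a/8}\Big)\leq N^{-1}.
\end{equation}

\emph{Step 4: conclusion.} Let $s_2$ be the minimum of $s_1$, of $1$ and of the first time at which $\|R_s\|>N^{a/8}$. Fix a value $\xi$ of the map and set $Z_s=(\xi,R_s\xi)$, so that $Z_0\leq\theta/2$. Up to time $s_2$ its jumps are $D_y=c_y|(\xi_y,R\xi)|^2$. The Cauchy--Schwarz inequality for the form $R$ gives $D_y\leq2\theta^2$, and \eqref{24} gives
\[
\int D_y\,\lambda'(dy)\leq2\|R\xi\|^2,\qquad\int D_y^2\,\lambda'(dy)\leq4N^{-a/2}.
\]
Take $\kappa=a\log N/(8\theta^2)$, so that $e^{\kappa D_y}\leq N^{a/4}$. Since $e^x\leq1+x+x^2e^x$ for $x\geq0$, the drift of $e^{\kappa Z}$ is at most
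\[
e^{\kappa Z}\big(\kappa(2-u)\|R\xi\|^2+4\kappa^2N^{-a/4}\big)\leq e^{\kappa Z}
\]
for small $\ve$. Therefore $\PP(Z_{s_2}>\theta)\leq e^{1-\kappa\theta/2}=eN^{-2}$. Summing over the values $\xi$ and adding \eqref{rough}, we obtain $\PP(s_1\leq1)\leq(1+e)/N$.
\end{proof}

\section{The limit problem}\label{s:3}

We first construct the response of one centre, on a general Gaussian space. Let $(\TT,\nu)$ be a $\sigma$-finite standard measure space with a frequency $\ome:\TT\to(0,\infty)$, such that preimages of Lebesgue null sets are null. Let $\FF$ be the set of nonempty finite unordered collections
\[
w=\{(\tau_1,\sigma_1),\dots,(\tau_m,\sigma_m)\},\qquad\tau_i\in\TT,\quad\sigma_i=\pm .
\]
We equip it with the measure $\hat\nu=\sum_m\frac1{m!}\sum_{\sigma}\nu^{\otimes m}$ and the frequency $\ome(w)=\sum\sigma_i\ome(\tau_i)$. We identify $\tau$ with $\{(\tau,+)\}$.

Let $W$ be a complex white noise on $\TT$, and let $L^2(\PP)$ refer to the $\sigma$-algebra it generates. The Wiener--It\^o map
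\[
I(B)=\sum_m\frac1{m!}\sum_\sigma\int B\;W^{\sigma_1}(d\tau_1)\cdots W^{\sigma_m}(d\tau_m)
\]
is unitary from $L^2(\FF)$ onto the centred elements of $L^2(\PP)$. We often identify $B$ with $I(B)$. The substitution $W\mapsto e^{-i\ome t}W$ defines a measure preserving flow $Q\mapsto Q_t$, which multiplies kernels by $e^{-i\ome(w)t}$. Functions of $\ome$, such as $\Lambda$, act on kernels by multiplication, and constants have frequency $0$. Let $\HH\subset L^2(\PP)$ be the space with norm $\|Q\|_\HH=\|\langle\ome\rangle^{1/4}Q\|_{L^2}$.

\begin{proposition}\label{p:response}
For $h\in L^2(\PP)$ there is a unique $Q=\RR(h)\in\HH\cap L^p(\PP)$ such that $F(Q)+\Lambda Q=h$ in the dual of $\HH\cap L^p(\PP)$. Moreover
\begin{equation}\label{lip}
\|\RR(h)-\RR(h')\|_\HH^2+\gamma\|\RR(h)-\RR(h')\|^p_{L^p}\leq C\|h-h'\|_{L^2}^2,
\end{equation}
where $C$ depends only on $\alpha$ and $\mu$.

Let $h=W(\Psi)$, and suppose that the image of $|\Psi|^2\nu$ under $\ome$ equals the image of $g\,dk$ under $|k|^2$. Then $Q$ is centred, the image of $|Q(w)|^2\hat\nu(dw)$ under $\ome$ has a density $S_g$, and
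\begin{equation}\label{first}
Q(\tau)=\chi_g(\ome(\tau))\,\Psi(\tau),\qquad\tau\in\TT .
\end{equation}
The functions $S_g$ and $\chi_g$ depend only on $g$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:mono}, the Browder--Minty theorem applies to $e^{i\beta}(F+\Lambda)$ on $\HH\cap L^p$. Testing the difference of two equations with the difference of the solutions gives \eqref{lip}.

Let $\mathcal A$ be the $\sigma$-algebra generated by all the $h_t$. We can also solve the equation within the $\mathcal A$-measurable functions. Conditional expectation on $\mathcal A$ commutes with the flow and is a contraction on $\HH\cap L^p$, so this solution is $\RR(h)$. Hence the joint law of $(h_t,Q_t)_{t\in\RE}$ depends only on the law of $(h_t)$, which is determined by $g$.

By uniqueness, the substitution $W\mapsto-W$ changes the sign of $Q$, so $\EE Q=0$. The density $S_g$ exists because $\ome$ pulls null sets back to null sets of $\FF$. Finally, if $A$ is orthogonal to all the functions $e^{-i\ome t}\Psi$, then $W(A)$ is independent of $\mathcal A$. So $Q|_\TT$ lies in the closed span of these functions, which is \eqref{first}.
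\end{proof}

With $\TT=\RE^3$, $\ome=|k|^2$, $\Psi=\sqrt g$ and $q(t)=Q_t$, this is the definition given in the introduction. The square root of a spectral density satisfies the triangle inequality, and $dk=2\pi\sqrt\ome\,d\ome$ on radial functions. Thus \eqref{lip} implies, with norms in $L^2(\RE^3_k)$,
\begin{equation}\label{hell}
\big\|\sqrt{S_g}-\sqrt{S_{g'}}\big\|+\big\|\chi_g\sqrt g-\chi_{g'}\sqrt{g'}\big\|\leq C\big\|\sqrt g-\sqrt{g'}\big\| .
\end{equation}
In particular $\CC$ is continuous on the nonnegative functions of $L^1$, and $\|\CC[g]\|_{L^1}\leq C\|g\|_{L^1}$.

\begin{lemma}\label{l:inv}
Let $e_t(k)=|1-e^{-i|k|^2t}|^2$. Then
\[
\int\CC[g]\,dk=0,\qquad\int e_t\,|\CC[g]|\,dk\leq C\int e_t\,g\,dk .
\]
If $\int|k|^2g\,dk<\infty$, then $\int|k|^2|\CC[g]|\,dk\leq C\int|k|^2g\,dk$ and $\int|k|^2\CC[g]\,dk=0$.
\end{lemma}
\begin{proof}
Test $F(Q)+\Lambda Q=h$ with $Q$ and take the imaginary part. This gives $\frac1{4\pi}\int_0^\infty\sqrt\ome S_g\,d\ome=\int\Im\chi_g\,g\,dk$, which is the first claim. The second follows from \eqref{lip} with $h'=h_t$, since $\|h_t-h\|^2=\int e_tg\,dk$. Integrating it against $t^{-2}dt$ gives the third.

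For the last claim, test the equation with $Q_t-Q_{-t}$ and take the real part. By stationarity,
\[
-\int\sin(|k|^2t)\,\CC[g]\,dk=A+B,
\]
where $A=\Re\EE\,F(Q)\overline{(Q_t-Q)}$ and $B=\Re\EE\,F(Q_t)\overline{(Q_t-Q)}$. Since $F$ is the gradient of a convex function and $Q_t$ has the law of $Q$, we have $A\leq0\leq B$. Using $\Re\Lambda\geq0$ and \eqref{lip},
\[
|A+B|\leq B-A\leq\Re\EE\,(h_t-h)\overline{(Q_t-Q)}\leq C\int e_tg\,dk=o(t).
\]
Divide by $t$ and let $t\to0$.
\end{proof}

\begin{remark}\label{r:four}
Let $\mu=1$, $\chi_0=(\alpha+\Lambda)^{-1}$ and $Q^0=\chi_0h$. By \eqref{lip}, $Q=Q^0-\gamma\chi_0(|Q^0|^2Q^0)+O(\gamma^2)$ in $\HH$ as $\gamma\to0$. Let $s$ be the spectral density of $Q^0$. On the set of frequencies absent from the incoming wave, Wick's formula gives
\[
S_g(\ome)=2\gamma^2|\chi_0(\ome)|^2\iint s(\ome_1)s(\ome_2)s(\ome_1+\ome_2-\ome)\,d\ome_1d\ome_2+O(\gamma^3)
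\]
in $L^1$. So the collisions are inelastic.
\end{remark}

We now choose the space $\TT$ that records the history of a wave. Let $\TT_0=\RE^3$, with Lebesgue measure and $\ome(k)=|k|^2$. Given $\TT_d$, form $\FF_d$ as above and put
\[
\TT_{d+1}=\RE^3\sqcup\{(Y,w):\ Y\in\operatorname{supp}n,\ w\in\FF_d,\ \ome(w)>0\}.
\]
On the second component the measure is $n(Y)\,dY\,\hat\nu(dw)$, and $\ome(Y,w)=\ome(w)$. These spaces increase with $d$. From now on $\TT$ is their union. We call the elements of $\TT$ \emph{trees} and those of $\FF$ \emph{forests}. The tree $k$ stands for an incident plane wave. The tree $(Y,w)$ stands for the spherical wave emitted by a centre at $Y$ that mixes the waves in $w$. Accordingly we define the phases
\[
\varphi_k(X)=k\cdot X,\qquad\varphi_w=\sum_i\sigma_i\varphi_{\tau_i},\qquad\varphi_{(Y,w)}(X)=\varphi_w(Y)+\sqrt{\ome(w)}\,|X-Y| .
\]
The wave vector $k_\tau(X)=\nabla\varphi_\tau(X)$ satisfies $|k_\tau|^2=\ome(\tau)$. By induction on $d$, the frequency pulls null sets back to null sets. Polar coordinates then show that
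\begin{equation}\label{null}
\text{for each $X$, the map $\tau\mapsto k_\tau(X)$ pulls null sets back to null sets.}
\end{equation}

Let $P_\tau(T)$ be the semigroup of the transport equation
\begin{equation}\label{transport}
(\partial_T+2\nabla\varphi_\tau\cdot\nabla+\Delta\varphi_\tau)\Psi=0 .
\end{equation}
For $\tau=k$ it is the translation by $2Tk$. For $\tau=(Y,w)$ it translates $|X-Y|\Psi$ outwards by $2T\sqrt\ome$ along the rays from $Y$, with zero inflow. In both cases it is an isometry of $L^2(\RE^3)$. Given an amplitude $Q(T,X,w)$, extended by zero to $T<0$, we define $\Psi=\KK Q$ by
\begin{equation}\label{K}
\Psi(T,\cdot,\tau)=\Psi^{\rm in}(T,\cdot,\tau)+i\int_0^TP_\tau(T-S)\big[n\,Q(S,\cdot,\tau)\big]dS,
\end{equation}
where
\begin{gather*}
\Psi^{\rm in}(T,X,k)=\sqrt{f_0(X-2Tk,k)},\\
\Psi^{\rm in}(T,X,(Y,w))=\frac{1}{4\pi|X-Y|}\,Q\Big(T-\frac{|X-Y|}{2\sqrt{\ome(w)}},Y,w\Big).
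\end{gather*}
The squared $L^2(dX)$ norm of the last function is $\frac{\sqrt\ome}{2\pi}\int_0^T|Q(S,Y,w)|^2dS$. Hence, if $d(S)^2=\int\|(Q-Q')(S,X)\|_\HH^2\,n(X)\,dX$,
\begin{equation}\label{Kbound}
\|\KK Q(T)-\KK Q'(T)\|_{L^2(\RE^3\times\TT)}\leq C\Big(\int_0^Td(S)^2dS\Big)^{1/2}+C\int_0^Td(S)\,dS .
\end{equation}

\begin{theorem}\label{t:limit}
Let $0\leq f_0\in L^1(\RE^6)$. Equation \eqref{kinetic} has a unique nonnegative distributional solution $f\in C([0,\infty),L^1(\RE^6))$. It conserves the mass $\int f$ and, when this is finite, the energy $\int|k|^2f$. Any two solutions satisfy
\begin{equation}\label{contr}
\|\sqrt{f(T)}-\sqrt{f'(T)}\|_{L^2}\leq e^{CT}\|\sqrt{f(0)}-\sqrt{f'(0)}\|_{L^2}.
\end{equation}
Moreover the system
\begin{equation}\label{lift}
\Psi=\KK Q,\qquad Q(T,X)=\RR\big(W(\Psi(T,X))\big)
\end{equation}
has a unique solution with $\Psi\in C([0,\infty),L^2(\RE^3\times\TT))$, and for bounded $a$
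\begin{equation}\label{push}
\int a(X,k)f(T,X,k)\,dX\,dk=\int a(X,k_\tau(X))\,|\Psi(T,X,\tau)|^2\,dX\,\nu(d\tau).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{lip} and \eqref{Kbound}, Picard iteration solves \eqref{lift} uniquely on every bounded interval. By \eqref{null}, formula \eqref{push} defines a nonnegative $f\in C([0,\infty),L^1)$ with $f(0)=f_0$. Proposition \ref{p:response} applies at each $(T,X)$ with $g=f(T,X,\cdot)$. By \eqref{K} and \eqref{first},
\[
\partial_T|\Psi|^2+\operatorname{div}(2k_\tau|\Psi|^2)=-2n\Im\chi_f(\ome(\tau))\,|\Psi|^2 .
\]
For $\tau=(Y,w)$ this holds away from $Y$, and an isotropic flux of total size $\frac{\sqrt\ome}{2\pi}|Q(T,Y,w)|^2$ leaves the point $Y$. Multiply by $a(X,k_\tau(X))$, with $a\in C_c^\infty$, and integrate in $X$ and $\tau$. Since $k_\tau$ is constant along the rays, we get the transport term and the loss term of \eqref{kinetic} in weak form. The flux contributes
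\[
\int n(Y)\int_0^\infty\frac{\sqrt\ome}{2\pi}S_f(\ome)\int_{\mathbb S^2}a(Y,\sqrt\ome\,e)\frac{de}{4\pi}\,d\ome\,dY=\int n\,a\,\frac{S_f(|k|^2)}{4\pi^2}\,dY\,dk .
\]
So $f$ solves \eqref{kinetic}.

Let now $f,f'$ be any two solutions. They are absolutely continuous along almost every line $(X+2Tk,k)$. There $\dot f=P-2b\sqrt f$, with $P=nS_f/4\pi^2\geq0$ and $b=n\Im\chi_f\sqrt f$, and similarly for $f'$. For $u=\sqrt{f+\delta}$ and $u'=\sqrt{f'+\delta}$,
\[
\frac d{dT}(u-u')^2=(u-u')\Big(\frac Pu-\frac{P'}{u'}\Big)-2(u-u')\Big(\frac{b\sqrt f}u-\frac{b'\sqrt{f'}}{u'}\Big).
\]
The first term equals $P+P'-Pu'/u-P'u/u'$, so it is at most $(\sqrt P-\sqrt{P'})^2$. As $\delta\to0$, the second tends to $-2(\sqrt f-\sqrt{f'})(b-b')$, and it is dominated by $2|\sqrt f-\sqrt{f'}|(|b|+|b'|)$. Integrate over all variables and use \eqref{hell} and Gronwall's lemma. This proves \eqref{contr}, hence uniqueness.

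Mass conservation follows from Lemma \ref{l:inv}. The same lemma gives $\int e_tf(T)\leq e^{CT}\int e_tf_0$. Integrating against $t^{-2}dt$, we see that a finite energy stays locally bounded. By the last part of the lemma it is conserved.
\end{proof}

\section{The scaled problem}\label{s:4}

Let $\bG$ be the causal operator whose symbol is the matrix with entries $G_z(y_j-y_l)$ for $j\neq l$ and zero diagonal. With $h^0_j(t)=(U(t)\psi_0^\ve)(y_j)$, equation \eqref{charge} reads
\begin{equation}\label{charge2}
F(q)+\Lambda q-\bG q=h^0\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
Since $\EE\|\psi_0^\ve\|^2=\ve^{-3}\|f_0\|_{L^1}$, the function $t\mapsto(U(t)\psi^\ve_0)(y)$ belongs to $L^2((0,\infty),e^{-2\eta t}dt)$ for all $\eta>0$ and almost every $y$. By independence, each $h_j^0$ has this property almost surely.

\begin{theorem}\label{t:scaled}
Almost surely \eqref{charge2} has a unique solution $q$ which vanishes for $t<0$ and satisfies $q1_{[0,t]}\in H^{1/4}(\RE)\cap L^p(\RE)$ for all $t$. The function $\psi^\ve$ given by \eqref{field} belongs to $C([0,\infty),L^2(\RE^3))$.
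\end{theorem}
\begin{proof}
For a fixed configuration the symbol of $\bG$ is bounded on $\Im z\geq0$. For large $\eta$ it is therefore dominated by the lower bound $c|z|^{1/2}$ of Lemma \ref{l:mono}. Consider the functions $q$ vanishing for $t<0$ with $e^{-\eta t}q\in H^{1/4}$ and $q\in L^p(e^{-2\eta t}dt)$. On this space $e^{i\beta}(F+\Lambda-\bG)$ is strictly monotone and coercive for the pairing $\sum_j\int e^{-2\eta t}u_j\bar v_j\,dt$. The Browder--Minty theorem gives a solution. Multiplication by $1_{[0,t]}$ is bounded on $H^{1/4}$ and strongly continuous in $t$, so the statement on $\psi^\ve$ follows from \eqref{onecentre}.

By causality, the equation on $(0,t)$ involves only $q1_{[0,t]}$. It can be tested with any element of $H^{1/4}\cap L^p$ supported in $[0,t]$, because $C_c^\infty(0,t)$ is dense among these. Testing the difference of two equations with $(q-q')1_{[0,t]}$ gives uniqueness.
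\end{proof}

In this proof $\eta$ depends on the configuration. To reach kinetic times we need $\eta=O(\ve)$. Fix a smooth function $\zeta$ with $0\leq\zeta\leq1$, $\zeta=0$ on $[0,1/2]$ and $\zeta=1$ on $[1,\infty)$. Split $\bG=\bg+\bn$, where the symbol $\bg_z$ of $\bg$ has entries $g_z(y_j-y_l)$ and
\[
g_z(x)=\zeta(|x|/r)\,G_z(x).
\]

\begin{proposition}\label{p:matrix}
There is $C_0$, depending only on $n$, such that for every fixed $K\geq1$, with probability tending to one,
\[
\|\bg_z\|\leq C_0K^{-1/2}\langle z\rangle^{1/2}\qquad\text{for all $z$ with }\Im z=K\ve .
\]
\end{proposition}
\begin{proof}
Here $C$ is independent of $K$, and $\ve$ is small depending on $K$. With probability tending to one $\#\Pi\leq C\ve^{-2}$. Then the trivial bound $\|\bg_z\|\leq\#\Pi$ settles the range $|z|>\ve^{-6}$. Also $\|\partial_z\bg_z\|\leq C\ve^{-5/2}$, so in the remaining range it suffices to consider an $\ve^3$-net, which has $O(\ve^{-9})$ points. We fix $z$ with $|z|\leq\ve^{-6}$, put $\sigma^2=\langle z\rangle^{1/2}/K$, and prove
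\begin{equation}\label{fixedz}
\PP(\|\bg_z\|>C\sigma)\leq\ve^{12}.
\end{equation}

\emph{Step 1: columns.} Let $\xi_y=g_z(\cdot-y)\in L^2(\ve\,dx)$. We have $\ve\|G_z-g_z\|_{L^2}^2\leq\ve r$. So \eqref{resolvent} gives
\begin{equation}\label{xi}
\|\xi_y\|\leq\sigma,\qquad|(\xi_y,\xi_{y'})|\leq r^{-1}+2\sigma\sqrt{\ve r}\quad\text{if }|y-y'|\geq r .
\end{equation}
Convolution with $\ve g_z$ has norm on $L^2$ at most $K^{-1}+\ve\|G_z-g_z\|_{L^1}\leq K^{-1}+\ve r^2\leq2\sigma$. Hence $\int|(\xi_y,v)|^2\ve\,dy\leq4\sigma^2\|v\|^2$. The Lipschitz constant of $\xi$ is at most $C\ve^{-3}\sigma$.

Let $\Pi'$ be a Poisson process of constant intensity $\|n\|_\infty\ve$ in the ball $|y|\leq\ve^{-5}$. Lemma \ref{l:cov} applies to $\xi_y/(C\sigma)$. Outside an event of probability $\ve^{30}$ we obtain
\begin{equation}\label{col}
\int\Big|\sum_{y'\in\Pi'}v_{y'}\,g_z(y-y')\Big|^2\ve\,dy\leq C\sigma^2\|v\|^2\qquad\text{for all }v\in\ell^2(\Pi').
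\end{equation}

\emph{Step 2: rows.} For $y$ in a ball $|y|\leq C/\ve$ containing $\operatorname{supp}\lambda$, let $\xi'_y=(g_z(y-y'))_{y'\in\Pi'}\in\ell^2(\Pi')$. The product $(\xi'_{y_1},\xi'_{y_2})$ is a sum over $\Pi'$, with terms bounded by $r^{-2}$ and variance at most $C\ve/r$. Its mean is $\|n\|_\infty(\xi_{y_1},\xi_{y_2})$ up to an exponentially small error, because $\Im\sqrt z\geq\ve^4/2$. By Bernstein's inequality it is within $r^{-1}$ of its mean, except with probability $Ce^{-cr}$.

When $\#\Pi'\leq\ve^{-16}$, the map $\xi'$ has Lipschitz constant at most $C\ve^{-11}$. A union bound over a net of polynomial size therefore gives
\[
\sup_{y_1,y_2}\big|(\xi'_{y_1},\xi'_{y_2})-\|n\|_\infty(\xi_{y_1},\xi_{y_2})\big|\leq3r^{-1}
\]
outside an event of probability $\ve^{30}$. With \eqref{xi} and \eqref{col}, this verifies the hypotheses of Lemma \ref{l:cov} for $\xi'_y/(C\sigma)$ and the intensity $\lambda/2$, conditionally on $\Pi'$. So if $\Pi_1$ is an independent Poisson process of intensity $\lambda/2$, the matrix $(g_z(y-y'))_{y\in\Pi_1,\,y'\in\Pi'}$ has norm at most $C\sigma$, except with probability $3\ve^{30}$.

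\emph{Step 3: decoupling.} Split $\Pi=\Pi_1\cup\Pi_2$ by fair coin tosses, and let $P_1,P_2$ be the coordinate projections. The two parts are independent Poisson processes of intensity $\lambda/2$, and $\Pi_2$ can be enlarged to $\Pi'$ by adding independent points. Hence $\PP(\|P_1\bg_zP_2\|>C\sigma)\leq3\ve^{30}$. Since $\bg_z$ has zero diagonal, it equals the average of $4P_1\bg_zP_2$ over the coins. By convexity and the Cauchy--Schwarz inequality,
\[
\EE(\|\bg_z\|-4C\sigma)_+\leq4\big(\EE(\#\Pi)^2\big)^{1/2}(3\ve^{30})^{1/2}\leq C'\ve^{13}.
\]
Markov's inequality gives \eqref{fixedz}.
\end{proof}

We now fix $K\geq1$ such that $C_0K^{-1/2}\leq c/2$, with $c$ as in Lemma \ref{l:mono}, and we set $\eta=K\ve$. For families $u=(u_j)$ we use the normalized norms
\[
\|u\|_s^s=\ve^3\sum_j\int_0^\infty e^{-2\eta t}|u_j|^sdt,\qquad\|u\|_*^2=\frac{\ve^3}{2\pi}\sum_j\int_\RE\langle z\rangle^{1/2}|\hat u_j(z)|^2d\ome .
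\]
We write $|u_j|_\eta$ for the norm in $L^2((0,\infty),e^{-2\eta t}dt)$. The near part $\bn$ has large entries, but the next lemma shows that the nonlinearity dominates it.

\begin{lemma}\label{l:pairs}
There are numbers $\delta_\ve\to0$ such that, with probability tending to one,
\[
\ve^3\sum_{0<|y_j-y_l|<r}\frac{|u_j|_\eta\,|v_l|_\eta}{|y_j-y_l|}\leq\delta_\ve\|u\|_p\|v\|_p\qquad\text{for all }u,v .
\]
\end{lemma}
\begin{proof}
The expected number of centres with at least three others within distance $r$ is at most $C\ve^{-2}(\ve r^3)^3\to0$. The expected number of pairs closer than $d_0=\ve^{1/3}/|\log\ve|$ is at most $C\ve^{-1}d_0^3\to0$. We may thus assume that neither occurs.

Let $\theta=p/(p-2)=1+1/\mu$. H\"older's inequality, first in $t$ and then over the pairs, bounds the left hand side by $CZ^{1/\theta}\|u\|_p\|v\|_p$, where
\[
Z=\ve^2\sum_{d_0\leq|y_j-y_l|<r}|y_j-y_l|^{-\theta}.
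\]
We have $\EE Z\leq C\ve\int_{d_0}^rs^{2-\theta}ds$. This tends to zero because $\theta<6$.
\end{proof}

Let $\Omega_\ve$ be the event on which the bounds of Proposition \ref{p:matrix} and Lemma \ref{l:pairs} hold. Then $\PP(\Omega_\ve)\to1$.

\begin{proposition}\label{p:stab}
Let $\tilde q_j\in C_c^\infty(0,\infty)$, and put $e=F(\tilde q)+\Lambda\tilde q-\bg\tilde q-h^0$. On $\Omega_\ve$, for small $\ve$ and all $t\geq0$,
\[
\ve^3\big\|\psi^\ve(t)-U(t)\psi_0^\ve-\psi[\tilde q](t)\big\|^2_{L^2}\leq Ce^{2K\ve t}\Big(\big(\|e\|_{p'}+\delta_\ve\|\tilde q\|_p\big)^{p'}+\delta_\ve\Big).
\]
\end{proposition}
\begin{proof}
Let $u=(q-\tilde q)1_{[0,t]}$. On $(0,t)$,
\[
F(q)-F(\tilde q)+\Lambda u-\bg u=\bn u+\bn\tilde q-e .
\]
Multiply by $e^{i\beta}$, test with $u$ in the weighted pairing and take the real part. Lemma \ref{l:mono}, Proposition \ref{p:matrix} and Lemma \ref{l:pairs} give
\[
\tfrac c2\|u\|_*^2+c\gamma\|u\|_p^p\leq\delta_\ve\|u\|_p^2+\big(\|e\|_{p'}+\delta_\ve\|\tilde q\|_p\big)\|u\|_p .
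\]
Since $p>2$, Young's inequality yields
\begin{equation}\label{ubound}
\|u\|_*^2+\|u\|_p^p\leq C\big(\|e\|_{p'}+\delta_\ve\|\tilde q\|_p\big)^{p'}+C\delta_\ve .
\end{equation}
The function to be estimated is $\psi[u](t)$. For $s\geq t$ the field $\psi[u](s)$ evolves freely, so its norm is constant. By Plancherel's theorem and \eqref{resolvent},
\begin{align*}
\frac{e^{-2\eta t}}{2\eta}\|\psi[u](t)\|^2&\leq\int_0^\infty e^{-2\eta s}\|\psi[u](s)\|^2ds\\
&=\frac1{2\pi\eta}\int_\RE\sum_{j,l}\overline{\hat u_j}\,\hat u_l\,\Im G_z(y_j-y_l)\,d\ome .
\end{align*}
The last matrix is $\Re\sqrt z/4\pi+(\bg_z-\bg_z^*)/2i+(\bn_z-\bn_z^*)/2i$. Therefore
\[
\ve^3\|\psi[u](t)\|^2\leq Ce^{2\eta t}\big(\|u\|_*^2+\delta_\ve\|u\|_p^2\big),
\]
and \eqref{ubound} concludes the proof.
\end{proof}

\section{Estimates on the approximate charges}\label{s:5}

In this section we turn amplitudes on $\FF$ into functions of the actual centres and of the actual initial datum.

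Unfolding its recursive definition, we draw a forest $w$ as a rooted graph. The children of the root are the top nodes of the trees of $w$. Every other node is either a \emph{vertex} $v$, with a position $Y_v$ and a frequency $\ome_v>0$, or a \emph{leaf} $\ell$, with a momentum $k_\ell$. Each edge carries a sign. Let $s_v$, $s_\ell$ be the products of the signs on the path from the root. If $v^+$ denotes the parent of $v$, and the root has position $X$, then
\begin{equation}\label{phase}
\varphi_w(X)=\sum_vs_v\sqrt{\ome_v}\,|Y_v-Y_{v^+}|+\sum_\ell s_\ell\,k_\ell\cdot Y_{\ell^+}.
\end{equation}
All frequencies are signed sums of the $|k_\ell|^2$. The \emph{shape} of $w$ is the signed graph without positions and momenta. Integration against $\hat\nu$ consists of a sum over shapes with ordered children, with a weight $1/m!$ for each node that has $m$ children, and an integral against $\prod n(Y_v)\,dY_v\prod dk_\ell$.

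Let $\Xi(dw)$ be defined by the same sum, with the multiple stochastic integral against $\prod\mathcal N(dY_v)\prod W_0^{s_\ell}(dk_\ell)$ in place of the last integral. We call $B\in L^2(\FF)$ \emph{finite} if it is supported on finitely many shapes, and then we put
\[
J_{t,x}[B]=\int B(w)\,e^{i\varphi_w(\ve x)/\ve-i\ome(w)t}\;\Xi(dw).
\]
By Section \ref{s:stoch}(b),
\begin{equation}\label{Jbound}
\EE|J_{t,x}[B]|^2\leq C\|B\|^2_{L^2(\FF)},
\end{equation}
where $C$ depends only on the set of shapes. We call $B$ \emph{elementary} if, in addition, it is a bounded Borel function that vanishes when some $|k_\ell|$ is large.

\begin{lemma}\label{l:gauss}
Let $B_1,\dots,B_m$ be finite, let $x_i=X_i/\ve+v_i$ with $X_i,v_i$ fixed, and let $t$ depend arbitrarily on $\ve$. Then
\[
\big(J_{t,x_i}[B_i]\big)_{i\leq m}\longrightarrow\big(I_{X_i}(B_i\,e^{i\nabla\varphi_w(X_i)\cdot v_i})\big)_{i\leq m}
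\]
in law and with second moments. Here the $I_X$ are copies of $I$, independent for distinct $X$. If the $B_i$ are elementary, all joint moments converge, and they are bounded uniformly in $\ve\leq1$, $t$ and the points $x_i$.
\end{lemma}
\begin{proof}
Suppose first that the $B_i$ are elementary. Conjugation only reverses the signs of the edges at the root, so it suffices to study $\EE\prod_iJ_{t,x_i}[B_i]$. In the diagram formula every term is bounded uniformly, and the terms with a block of three or more vertices are $O(\ve)$. Moreover $(\varphi_w(X+\ve v)-\varphi_w(X))/\ve\to\nabla\varphi_w(X)\cdot v$ for almost every $w$. By dominated convergence we can absorb the corresponding factor into $B_i$ and assume $v_i=0$.

We are left with diagrams in which all vertices and all leaves are paired. Fix the momenta. The total phase is the sum of the expressions \eqref{phase}. As a function of the positions of the pairs of vertices, it has the form considered in Lemma \ref{l:osc}, up to a constant. By that lemma and dominated convergence, a diagram tends to zero unless all the coefficients vanish on a set of momenta of positive measure. We determine the diagrams for which this happens.

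Let $V$ be the number of pairs of vertices. Form the graph whose nodes are these pairs and one common root, and draw the edge from $v$ to $v^+$ for each of the $2V$ vertices. This graph is connected and has no loops. An edge drawn only once would have the nonzero coefficient $\pm\sqrt{\ome_v}$. So there are at most $V$ distinct edges, and the graph is a tree in which every edge is drawn exactly twice.

Each forest is mapped injectively into this tree. Hence the path from $v$ to its root is mapped onto the unique path from its pair to the root. It follows that paired vertices have parents that are paired or are both roots. The coefficient of their common edge is $s_v\sqrt{\ome_v}+s_{v'}\sqrt{\ome_{v'}}$, so $s_v=-s_{v'}$. Paired leaves have opposite signs too. Their parents are also paired or both roots, since otherwise some linear coefficient $\kappa_a$ would be nonzero for almost all momenta.

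We have shown that the diagram matches the trees of the forests in pairs, by isomorphisms that preserve the internal signs. Matched trees belong to different forests and have opposite signs at the root. Suppose that two matched trees have roots $X_i\neq X_j$. If their top nodes are vertices, the coefficient of the distance to $X_i$ is nonzero, and the diagram tends to zero. If they are single leaves, the integral of $e^{\pm ik\cdot(X_i-X_j)/\ve}$ in $k$ makes it tend to zero. In the remaining diagrams the phase and the total frequency vanish identically.

For a given ordered tree, the choices of a second ordered tree and of an isomorphism correspond to the reorderings of the children of its vertices. Their number cancels the weight of the second tree. So each matched pair contributes one integration against $\nu(d\tau)$. The resulting sum is the Gaussian diagram formula for $\EE\prod_iI_{X_i}(B_i)$. This proves the convergence of moments.

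For elementary amplitudes $A_i$ on $\TT$ the limit is Gaussian, so convergence in law follows. Suppose next that $I(B)$ is a centred polynomial $P$ in such variables $W(A_i)$ and their conjugates. Then $B$ is elementary, and the convergence of moments gives $\EE|J[B]-P(J[A_i])|^2\to0$. Hence convergence in law holds for these $B$. By \eqref{Jbound} the convergence of second moments extends to all finite amplitudes. Since the polynomials are dense, convergence in law extends as well.
\end{proof}

For an amplitude $A(T,X,w)$ with finitely many shapes, define a family of functions of time by
\[
A^\sharp_j(t)=J_{t,y_j}[A(\ve t,\ve y_j)]\Big|_{\Pi\setminus\{y_j\}} .
\]
Let $\mathfrak m=e^{-2KT}n(X)\,dT\,dX$, a finite measure on $(0,\infty)\times\RE^3$. By the Mecke formula,
\begin{equation}\label{mecke}
\EE\|A^\sharp\|_s^s=\int\EE\big|J_{T/\ve,X/\ve}[A(T,X)]\big|^s\,d\mathfrak m ,
\end{equation}
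and likewise for functions of several such families.

An \emph{elementary charge} is a finite sum $Q$ of products $b(T,X)B(w)$, with $b\in C_c^\infty((0,\infty)\times\RE^3)$ and $B$ elementary. Its frequencies are bounded, so $Q_j^\sharp\in C_c^\infty(0,\infty)$. The functions $Q^\sharp_j$ are our approximate charges.

\begin{proposition}\label{p:prop}
Let $Q$ be an elementary charge and $\Psi=\KK Q$. Then $\Psi$ has finitely many shapes, and as $\ve\to0$
\begin{gather}
\ve^3\,\EE\big\|U(t)\psi_0^\ve+\psi[Q^\sharp](t)-J_{t,\cdot}[\Psi(T,\ve\,\cdot)]\big\|^2_{L^2}\to0\qquad(t=T/\ve,\ T\geq0),\label{P1}\\
\EE\|h^0+\bg Q^\sharp-\Psi^\sharp\|_2^2\to0,\label{P2}\\
\EE\|\Lambda Q^\sharp-(\Lambda Q)^\sharp\|_2^2\to0 .\label{P3}
\end{gather}
\end{proposition}
\begin{proof}
The statement on shapes is clear from \eqref{K}. By linearity we can treat separately the initial datum and one term $Q=bB$. All the fields are multiple integrals of bounded order, so it suffices to prove $L^2$ convergence of their kernels. The $L^2$ norms below are bounded uniformly in $\ve$ and $T$, and, for the terms containing $B$, in $w\in\operatorname{supp}B$. This justifies the uses of dominated convergence.

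\emph{Step 1: the free wave.} The kernel of $U(t)\psi^\ve_0(x)$ is
\[
e^{ik\cdot x-i|k|^2t}\,\big(e^{i\ve T\Delta}\sqrt{f_0(\cdot,k)}\big)(X-2Tk).
\]
The last factor converges to $\Psi^{\rm in}(T,X,k)$ in $L^2(\RE^6)$.

\emph{Step 2: one source.} Let $\ome=\ome(w)$, and let $\ve u_Y$ be the field generated by the charge $b(\ve t,Y)e^{-i\ome t}$ placed at $Y/\ve$. With $\varrho=|X-Y|$,
\[
u_Y(T,X)=\frac{e^{-i\ome t}}{4\pi\varrho}\,\frac1{2\pi}\int_\RE\hat b(\Omega,Y)\,e^{-i\Omega T+i\varrho\sqrt{\ome+\ve\Omega}/\ve}\,d\Omega .
\]
Hence $|u_Y|\leq C/\varrho$. If $\ome<0$, then $u_Y\to0$ pointwise. If $\ome>0$, then pointwise
\begin{equation}\label{wave}
e^{i\ome t-i\varrho\sqrt\ome/\ve}\,u_Y(T,X)\longrightarrow\frac{b(T-\varrho/2\sqrt\ome,\,Y)}{4\pi\varrho}.
\end{equation}
By \eqref{onecentre},
\begin{align*}
\|u_Y(T)\|^2_{L^2(dX)}&=\frac1{4\pi^2}\int_\RE(\ome+\ve\Omega)_+^{1/2}\Big|\int_0^Te^{i\Omega S}b(S,Y)\,dS\Big|^2d\Omega\\
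&\longrightarrow\frac{\ome_+^{1/2}}{2\pi}\int_0^T|b(S,Y)|^2dS,
\end{align*}
because the integrand is at most $C\langle\Omega\rangle^{-3/2}$. This is the squared norm of the pointwise limit. So the convergence also holds in $L^2(dX)$.

Now apply \eqref{split} to $\psi[Q^\sharp]$. The first term is an integral over pairs $(Y,w)$ with kernel $B(w)e^{i\varphi_w(Y)/\ve}u_Y$. By \eqref{wave} it is asymptotic to the contribution of $\Psi^{\rm in}(T,X,(Y,w))$ to $J[\Psi]$.

\emph{Step 3: the mean field.} The second term in \eqref{split} is an integral over forests with kernel $B(w)v_w$, where
\begin{equation}\label{mean}
(\partial_T-i\ve\Delta_X)v_w=i\,nb\,e^{i(\varphi_w-\ome T)/\ve},\qquad v_w(0)=0 .
\end{equation}
By unitarity, $v_w(T)\in L^2(dX)$ depends continuously on $nb\in L^1_TL^2_X$, uniformly in $\ve$. To find its limit we may thus replace $nb$ by a smooth function $b'$ with compact support in $(0,\infty)\times O$, where $O$ is any open set of full measure. For a smooth amplitude $a$,
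\begin{multline}\label{WKB}
e^{-i(\varphi_w-\ome T)/\ve}(\partial_T-i\ve\Delta)\big(a\,e^{i(\varphi_w-\ome T)/\ve}\big)\\
=\frac i\ve Da+(\partial_T+2\nabla\varphi_w\cdot\nabla+\Delta\varphi_w)a-i\ve\Delta a,
\end{multline}
where $D=|\nabla\varphi_w|^2-\ome(w)$.

If $w=\tau\in\TT$, then $D=0$. Let $O$ be the set where $\varphi_\tau$ is smooth, and take $a=i\int_0^TP_\tau(T-S)b'(S)\,dS$. It is smooth with compact support in $O$, locally uniformly in $T$. By \eqref{WKB} it gives a solution of \eqref{mean} up to $O(\ve)$. This produces the integral term in \eqref{K}.

For all other forests,
\[
D=\Big|\sum_i\sigma_ik_{\tau_i}\Big|^2-\sum_i\sigma_i|k_{\tau_i}|^2
\]
is a nonzero polynomial in the wave vectors. By \eqref{null} and Fubini's theorem, for almost every $w$ the open set $O$ where $\varphi_w$ is smooth and $D\neq0$ has full measure. The amplitude $a=\ve b'/D$ then gives a solution of \eqref{mean} up to $O(\ve)$. Hence $v_w(T)\to0$ in $L^2$. This completes the proof of \eqref{P1}.

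\emph{Step 4: the field at a centre.} By the Mecke formula, to prove \eqref{P2} we add a centre at $X/\ve$ to $\Pi$, compute the field it receives, and integrate the mean square error against $\mathfrak m$.

First ignore the effect of the new centre on the other charges. The received field is then the one computed in Steps 1--3, with the additional factor $\zeta(\varrho/\ve r)$. In Step 2 this factor tends boundedly to $1$. In Step 3 it changes $v_w$ by at most $C\ve^{-1}\int_{\varrho<\ve r}\varrho^{-1}dY\leq C\ve r^2\to0$. So this field is asymptotic to $J[\Psi]$.

It remains to show that the reaction of the other charges is negligible. By Section \ref{s:stoch}(d), it is a finite sum of terms in which one vertex $v$ of $w$ is frozen at $Y_v=X$, each with a factor $\ve$. Apply \eqref{split} to such a term. The first part has a kernel bounded by $C\ve/\varrho$, so it is $O(\ve)$ in $L^2$. The second part has the kernel
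\[
B(w)\int n(Y)\,\zeta(\varrho/\ve r)\,u_Y(T,X)\,e^{i\varphi_w(Y)/\ve}\,dY,\qquad Y_v=X .
\]
This kernel is bounded and has bounded support. It tends to zero if $\ome(w)<0$. If $\ome(w)>0$, by \eqref{wave} it is, up to $o(1)$, an oscillatory integral in $Y$ with phase
\[
\sqrt{\ome(w)}\,|Y-X|+\varphi_w(Y).
\]
We may assume that the other vertices are not at $X$. If $v$ is not a child of the root, the coefficient of $|Y-X|$ is $\sqrt{\ome(w)}\neq0$. If $v$ is the top of the tree $(\tau,\sigma)\in w$, the coefficient is $\sqrt{\ome(w)}+\sigma\sqrt{\ome(\tau)}$. This vanishes only if $\sigma=-$ and $\ome(w)=\ome(\tau)$. In that case the quadratic form $\ome(w)-\ome(\tau)$ contains the squared momenta of $\tau$ with coefficients $\pm2$, so it vanishes only on a null set. By Lemma \ref{l:osc} the kernel tends to zero almost everywhere, hence in $L^2$. This proves \eqref{P2}.

\emph{Step 5: the operator $\Lambda$.} By Plancherel's theorem,
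\begin{multline*}
\ve\,\big|(\Lambda-\Lambda(\ome))\big(b(\ve t,X)e^{-i\ome t}\big)\big|_\eta^2\\
=\frac1{2\pi}\int_\RE|\Lambda(\ome+\ve(\Omega+iK))-\Lambda(\ome)|^2\,|\hat b(\Omega+iK,X)|^2d\Omega\leq C\ve,
\end{multline*}
since $\Lambda(z)$ is H\"older continuous of order $1/2$. With the Mecke formula this gives \eqref{P3}.
\end{proof}

\section{Convergence to the limit dynamics}\label{s:6}

Let $(\Psi,Q)$ be the solution of \eqref{lift}. We first show that elementary charges solve this system with arbitrary precision.

\begin{lemma}\label{l:approx}
There are elementary charges $Q_l$ such that $\Psi_l=\KK Q_l$ satisfies $\Psi_l(T)\to\Psi(T)$ in $L^2(\RE^3\times\TT)$ for every $T$, and
\[
\mathcal E_l:=\int\EE\big|F(Q_l)+\Lambda Q_l-W(\Psi_l)\big|^{p'}d\mathfrak m\longrightarrow0 .
\]
\end{lemma}
\begin{proof}
By \eqref{lip} and mass conservation, $Q$ belongs to $\mathcal X=L^2(\mathfrak m;\HH)\cap L^p(\mathfrak m\otimes\PP)$. Let $\phi\in C_c^\infty(\RE)$ with $\phi(0)=1$. The operator $\phi_\delta=\phi(\delta\ome)$ is an average of the flow against an integrable function. So it is bounded on each $L^s(\PP)$, $1\leq s<\infty$, uniformly in $\delta$, and it tends strongly to the identity as $\delta\to0$. Thus $\phi_\delta Q\to Q$ in $\mathcal X$, and in $L^{p'}(\mathfrak m\otimes\PP)$
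\[
F(\phi_\delta Q)+\Lambda\phi_\delta Q=F(\phi_\delta Q)+\phi_\delta\big(W(\Psi)-F(Q)\big)\longrightarrow W(\Psi).
\]
Polynomials in the variables $W(A)$ and their conjugates, with $A$ elementary, are dense in $L^p(\PP)$ \cite{Ja}. Since $Q$ is centred, it is a limit in $L^p(\mathfrak m\otimes\PP)$ of elementary charges $Q'$. For fixed $\delta$ the charges $\phi_\delta Q'$ are elementary and converge to $\phi_\delta Q$ in $\mathcal X$. Also $\Lambda\phi_\delta Q'\to\Lambda\phi_\delta Q$ in $L^2(\mathfrak m\otimes\PP)$.

A diagonal choice gives elementary charges $Q_l\to Q$ in $\mathcal X$ with $F(Q_l)+\Lambda Q_l\to W(\Psi)$ in $L^{p'}$. By \eqref{Kbound}, $\Psi_l(T)\to\Psi(T)$ for every $T$. The same bound and Young's convolution inequality give $\Psi_l\to\Psi$ in $L^2(\mathfrak m\otimes\nu)$. As $\mathfrak m$ is finite and $p'<2$, the lemma follows.
\end{proof}

The next proposition describes the wave function itself in mean square. It is stronger than Theorem \ref{t:main}.

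\begin{proposition}\label{p:conv}
Let $T\geq0$ and $\delta>0$. There is a finite sum $A(X,\tau)$ of products of functions in $C_c^\infty(\RE^3)$ and elementary amplitudes on $\TT$ such that $\|A-\Psi(T)\|_{L^2}\leq\delta$ and, with $t=T/\ve$,
\[
\limsup_{\ve\to0}\ \EE\Big[1_{\Omega_\ve}\,\ve^3\big\|\psi^\ve(t)-J_{t,\cdot}[A(\ve\,\cdot)]\big\|^2_{L^2}\Big]\leq\delta^2 .
\]
\end{proposition}
\begin{proof}
Apply Proposition \ref{p:stab} with $\tilde q=Q_l^\sharp$. By \eqref{mecke} and Lemma \ref{l:gauss}, $\EE\|\tilde q\|_p^p$ is bounded as $\ve\to0$. By \eqref{P2} and \eqref{P3},
\[
e=F(Q_l^\sharp)+(\Lambda Q_l)^\sharp-\Psi_l^\sharp+e',\qquad\EE\|e'\|_2^2\to0 .
\]
Since $\mathfrak m$ is finite, H\"older's inequality gives $\EE\|e'\|_{p'}^{p'}\to0$. By \eqref{mecke},
\[
\EE\|e-e'\|_{p'}^{p'}=\int\EE\big|F(J[Q_l])+J[\Lambda Q_l]-J[\Psi_l]\big|^{p'}d\mathfrak m .
\]
For almost every $(T,X)$, the variable inside the modulus converges in law to $F(Q_l)+\Lambda Q_l-W(\Psi_l)$, by Lemma \ref{l:gauss}. Its second moment is at most $C_l(1+\|\Psi_l(T,X)\|^2)$, which is $\mathfrak m$-integrable. Since $p'<2$, we conclude that $\EE\|e\|_{p'}^{p'}\to\mathcal E_l$. Proposition \ref{p:stab} and \eqref{P1} now give
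\[
\limsup_{\ve\to0}\ \EE\Big[1_{\Omega_\ve}\,\ve^3\big\|\psi^\ve(t)-J_{t,\cdot}[\Psi_l(T,\ve\,\cdot)]\big\|^2\Big]\leq Ce^{2KT}\mathcal E_l ,
\]
where $C$ does not depend on $l$. Choose $l$ large by Lemma \ref{l:approx}. Then approximate $\Psi_l(T)$ in $L^2$ by a function $A$ of the stated form with the same shapes, and use \eqref{Jbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $a(X,k)=\int\check a(X,v)e^{ik\cdot v}dv$. Then
\begin{equation}\label{obs}
\ve^3\big(\psi,a(\ve x,-i\nabla)\psi\big)=\iint\check a(X,v)\,\overline{\psi(X/\ve)}\,\psi(X/\ve+v)\,dv\,dX .
\end{equation}
Since $\int\sup_X|\check a(X,v)|\,dv<\infty$, this functional is Lipschitz on bounded sets for the norm $\ve^{3/2}\|\psi\|_{L^2}$, uniformly in $\ve$. The same holds for the functional in ii).

Let $A$ be as in Proposition \ref{p:conv}, and evaluate both functionals on $x\mapsto J_{t,x}[A(\ve x)]$. By \eqref{Jbound}, the normalized norm of this field is bounded in mean square. By Lemma \ref{l:gauss} and dominated convergence, the expectations of the two functionals converge to
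\[
\int a(X,k_\tau(X))\,|A(X,\tau)|^2\,dX\,\nu(d\tau)
\]
and to
\[
\int a(X)\,\EE\,\Phi\Big(\big(W(A(X)e^{ik_\tau(X)\cdot x_i})\big)_{i\leq m}\Big)dX,
\]
respectively. Their variances tend to zero, because the limits at two points $X\neq X'$ are independent.

Both limits are continuous functions of $A\in L^2(\RE^3\times\TT)$. For $A=\Psi(T)$, by \eqref{push}, the first equals $\int af(T)$. In the second, the Gaussian vector then has covariance $\int f(T,X,k)e^{ik\cdot(x_i-x_j)}dk$, so it has the law of $(u_X(x_i))_{i\leq m}$. Since $\PP(\Omega_\ve)\to1$, letting $\delta\to0$ in Proposition \ref{p:conv} proves i) and ii).
\end{proof}

\end{document}
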